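\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Syn}{\mathcal{S}\mathrm{yn}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\End}{\operatorname{End}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
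\newtheorem{construction}[thm]{Construction}

\begin{document}

\title{Synthetic spectra and the exponents of the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $p$-primary part of the $n$-th stable homotopy group of spheres is annihilated by $p^{6k(k+2)}$ whenever $0<n\le p^{k}$. The power of $p$ needed is thus $O(\log^{2}n)$; the best previous bound was $o(n)$, and the image of $J$ shows that $\log n$ is sometimes necessary.

More generally, in any connective spectrum the classes of degree $n$ whose Adams--Novikov filtration exceeds a constant multiple of $\log n$ are annihilated by $p^{O(\log^{2}n)}$. The proof constructs an analogue of Tate cohomology over the moduli stack of formal groups, bounds its characteristic, and carries the bound through the deformation given by synthetic spectra.
\end{abstract}

\maketitle
\tableofcontents

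\section{Introduction}

The stable stem $\pi_{n}S$ is a finite abelian group for $n>0$, and so has an exponent at each prime $p$. We write
\[
\tors_{p}(n):=\min\{\,a \mid p^{a}\cdot \pi_{n}S_{(p)}=0\,\}.
\]
The image of $J$ contains an element of order $p^{j+1}$ in degree $2(p-1)p^{j}-1$ \cite{AdamsJ}, so that $\tors_{p}(n)$ is infinitely often as large as $\log_{p}n$. The known upper bounds are exponentially larger. They are obtained by counting the terms of an Adams-type spectral sequence, such as
\begin{equation}\label{eq:anss}
\mathrm{Ext}^{s,t}_{\BP_{*}\BP}(\BP_{*},\BP_{*}X)\Rightarrow \pi_{t-s}X,
\end{equation}
which can contribute to a given stem. Any two such terms might be joined by a hidden extension, and the count has to allow for all of them.

In this paper we show that almost none of these extensions occur. Outside of the first $O(\log n)$ lines of \eqref{eq:anss}, all of the remaining filtration quotients \emph{taken together} are annihilated by one small power of $p$.

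The model to keep in mind is a finite group $G$ acting on a spectrum. Multiplication by $|G|$ factors through an induced object. It therefore kills every class of positive filtration in the homotopy fixed point spectral sequence, however many lines that spectral sequence has. In weights up to $p^{k}$, the automorphisms of formal groups behave somewhat like a finite group of order $p^{k^{2}/2}$, and we prove that the sphere behaves accordingly.

There is no actual finite group here, and we do not know how to realize the algebraic analogues of induced objects as finite spectra of the right size. What makes the argument possible is Pstr\k{a}gowski's $\infty$-category of synthetic spectra \cite{Pst}, a deformation whose generic fibre is spectra and whose special fibre is algebraic. Objects of the special fibre need not extend over the deformation, but the localizations they define always do.

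\subsection{Statement of results}

Our main result holds at all primes, with constants independent of the prime.

\begin{thm}[\ref{thm:sphere}]\label{thm:A}
Let $p$ be a prime, $k\geq 1$ and $0<n\le p^{k}$. Then
\[
p^{6k(k+2)}\cdot \pi_{n}S_{(p)}=0 .
\]
In particular, $\tors_{p}(n)=O(\log^{2}n)$.
\end{thm}

This determines the largest value of $\tors_{p}$ in the first $n$ stems up to a factor of $O(\log n)$. We do not know whether the square can be removed.

The groups on the $E_{2}$-page for the sphere have small exponents, by an argument of Burklund with Adams operations \cite{Bur}. This accounts for the first few lines of \eqref{eq:anss}. The rest is covered by the following statement, in which the sphere plays no special role and there is no finiteness hypothesis.

\begin{thm}[\ref{thm:general}]\label{thm:B}
Let $X$ be a connective $p$-local spectrum, $k\geq1$ and $n\le p^{k}$. Every class in $\pi_{n}X$ of Adams--Novikov filtration at least $3k+2$ is annihilated by $p^{6k^{2}+5k}$.
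\end{thm}

The proof begins in the special fibre, Hovey's stable $\infty$-category of $\BP_{*}\BP$-comodules. There we construct a cofibre sequence $C\to\one\to R$, in which $C$ plays the role of group homology and $R$ that of Tate cohomology. Below, the \emph{weight} $w$ is half of the internal degree.

\begin{thm}[\ref{lem:loc}, \ref{thm:algebraic}]\label{thm:C}
For each $k\geq 1$ there is a finite localization $\one\to R$ of the unit of the stable $\infty$-category of $\BP_{*}\BP$-comodules, with fibre $C$, such that
\begin{enumerate}
\item $H^{s,w}(C)=0$ whenever $s>\frac{4w}{3p^{k}}+2k$, and
\item the unit of $R$ is annihilated by $p^{6k^{2}-k}$.
\end{enumerate}
\end{thm}

The important feature of the first part is that the intercept $2k$ is only logarithmic in $p^{k}$. We use this twice. The moduli stack of formal groups is built by adding one generator $t_{m}$ at a time, and each step meets only $O(k)$ obstructions to the vanishing of a power of $p$ in $R$. The costs of the steps add rather than multiply, which gives the second part. Then $C$ extends to a synthetic spectrum, and again only $O(k)$ obstructions separate the factorization of a power of $p$ through $C$ from its synthetic analogue.

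\subsection{Applications}

The bounds are proven for synthetic homotopy groups before inverting the deformation parameter $\tau$. Through the comparison theorem of \cite{Pst}, they hold motivically as well.

\begin{cor}[\ref{cor:motivic}]
If $0<n\le p^{k}$, then in every weight the $n$-th stable stem of the $p$-complete motivic sphere over $\mathbb{C}$ is annihilated by $p^{6k(k+2)}$.
\end{cor}

They also show that, up to a small power of $p$, only the first few Adams--Novikov differentials obstruct the existence of a homotopy class.

\begin{cor}[\ref{cor:cycles}]
Let $X$ be connective and let $y$ be a class in stem $n\le p^{k}$ of \eqref{eq:anss} which survives to the page $E_{3k+2}$. Then $p^{6k^{2}+5k}y$ is a permanent cycle.
\end{cor}

Lastly, the uniformity in $p$ gives an integral statement about exotic spheres.

\begin{cor}[\ref{cor:exotic}]
There is a constant $c$ such that for every $n\geq5$ the exponent of $\operatorname{coker}J_{n}$ is at most $e^{c\sqrt{n}}$. In particular, every homotopy $n$-sphere $\Sigma$ has a connected sum power $\Sigma^{\# N}$ with $1\le N\le e^{c\sqrt n}$ which bounds a parallelizable manifold.
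\end{cor}

\subsection{Relation to earlier work}

The first stable bound, $\tors_{2}(n)\le n/2+O(1)$, is due to Adams \cite{AdamsSHT}, and its odd-primary analogue follows from the vanishing line of Liulevicius \cite{Liu}. The linear coefficient was lowered by Davis and Mahowald \cite{DM}, by Gonz\'alez \cite{Gon} and by Burklund \cite[Appendix B]{BHS}. In \cite{Bur}, Burklund proved that $\tors_{p}(n)=o(n)$; to our knowledge this is the best bound in the literature. His estimate is linear in the height of the $E_{\infty}$-vanishing curve of \eqref{eq:anss}, which is sublinear by the nilpotence theorem. Hopkins and Smith conjecture that this height is $n^{1/2+o(1)}$, as recounted in \cite{Bur}, so that even their conjecture would only give a bound of that size. We make no use of the nilpotence theorem.

Several of our ingredients have a history. Vanishing lines governed by the classes $b_{i,j}$ go back to Anderson--Davis \cite{AD} and Miller--Wilkerson \cite{MW}. Self-maps given by powers of these classes, and the associated finite localizations, were developed over the Steenrod algebra by Palmieri \cite{Pal} and over $\BP_{*}\BP$ by Krause \cite{Kra}. We construct the self-maps directly, by the $p$-th power argument of Hopkins and Smith \cite{HS}, because we need explicit intercepts. Adding one generator $t_{m}$ at a time is Ravenel's method of descent \cite[Chapter 7]{Rav}, and the fact that $b_{i,j}$ has order $p$ is also a key input to \cite{DHS}. Lemma~\ref{lem:adams} is Burklund's argument \cite{Bur}, extended to the object $C$. The new steps are the bound on the characteristic of $R$ and its transport to topology.

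\subsection{Organization of the paper}

In \S\ref{sec:lines} we construct finite complexes of comodules with explicit vanishing lines, and from them the objects $C$ and $R$. In \S\ref{sec:char} we bound the order of the unit of $R$, first for a single generator $t_{m}$ and then by induction. These two sections are purely algebraic.

In \S\ref{sec:syn} we extend $C$ to a synthetic spectrum and prove Theorem~\ref{thm:B}. In \S\ref{sec:app} we deduce Theorem~\ref{thm:A} and the applications.

\subsection{Notation and conventions}

We fix a prime $p$ and an integer $k\geq1$, and work $p$-locally until the last corollary. The $p$-adic valuation is denoted by $\operatorname{val}$. The weight of an element is half of its internal degree, so that $v_{i}$ and $t_{i}$ have weight $p^{i}-1$. We use Hazewinkel's generators.

We write $\one$ for the unit comodule, $X(w)$ for the shift of $X$ which raises weights by $w\in\frac12\Z$, and
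\[
H^{s,w}(X):=[\one(w),\Sigma^{s}X].
\]
The \emph{stem} of the bidegree $(s,w)$ is $2w-s$. Truncations of complexes are indexed cohomologically.

\section{Vanishing lines for comodules}\label{sec:lines}

In this section we construct finite complexes over truncations of $\BP_{*}\BP$ whose cohomology vanishes above a line of small slope and small intercept. We then pass to the associated localizations.

\subsection{Truncated Hopf algebroids}

For $0\le m\le\infty$ let
\[
A_{m}=\Z_{(p)}[v_{1},\dots,v_{m}],\qquad \Gamma_{m}=A_{m}[t_{1},\dots,t_{m}].
\]
For reasons of weight, $(A_{m},\Gamma_{m})$ is a sub-Hopf algebroid of $(A_{\infty},\Gamma_{\infty})=(\BP_{*},\BP_{*}\BP)$. For $1\le m<\infty$ we also have the quotient Hopf algebroid
\[
\Phi_{m}=\Gamma_{m}/(t_{1},\dots,t_{m-1})=A_{m}[t_{m}].
\]
In it $t_{m}$ is primitive, $v_{1},\dots,v_{m-1}$ are invariant and $\eta_{R}(v_{m})=v_{m}+pt_{m}$.

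\begin{notation}
We let $(A,\Gamma)$ stand for any one of $(A_{m},\Gamma_{m})$ and $(A_{m},\Phi_{m})$, and $J$ for the set of $i$ such that $t_{i}$ is one of its generators. The ideal $I=(p,v_{1},v_{2},\dots)$ of $A$ is invariant, and $\F_{p}$ denotes the comodule $A/I$.

We write $\D(\Gamma)$ for the Ind-completion of the thick subcategory generated by the $\one(w)$ in the derived $\infty$-category of comodules. For $\Gamma_{\infty}$ this is Hovey's stable $\infty$-category \cite{Hov}, \cite[\S3.2]{Pst}. A map of Hopf algebroids induces a cocontinuous symmetric monoidal base change functor. We suppress it from the notation and write, for example, $H^{s,w}(\Phi_{m};X)$.

A \emph{cell} of bidegree $(s,w)$ is the object $\Sigma^{-s}\one(w)$, and a \emph{finite complex} is an iterated extension of finitely many cells. A finite complex is also an object of the derived $\infty$-category, where we can tensor it with any comodule.
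\end{notation}

All of these Hopf algebroids degenerate to products of additive groups.

\begin{lemma}\label{lem:filtration}
One can assign positive degrees to the $v_{i}$ and $t_{i}$ so that the resulting increasing filtration by monomials makes each $(A,\Gamma)$ a filtered Hopf algebroid, and so that in $\gr\Gamma=A[t_{i}\mid i\in J]$ the two units agree and the $t_{i}$ are primitive.
\end{lemma}

\begin{proof}
Choose the degrees in the order $t_{1},v_{1},t_{2},v_{2},\dots$. The reduced coproduct of $t_{i}$, the sum of $t_{i}$ and its conjugate, and $\eta_{R}(v_{i})-v_{i}$ are polynomials in generators which come earlier than $t_{i}$, $t_{i}$ and $v_{i}$, respectively. Take the degree of each generator to be larger than that of the corresponding polynomials.
\end{proof}

Finite complexes can be identified with finite semifree differential graded modules over the cobar complex of $\Gamma$. By a \emph{filtered complex} we mean such a module $Y$ with a filtration degree attached to each basis element, so that the differential does not raise filtration. Then $\gr Y$ is a finite complex over $\gr\Gamma$ with an extra grading. The complexes computing $H^{*}(Y\otimes\F_{p})$ and $H^{*}(\End Y)$ are filtered, and the filtrations are finite in each bidegree. We thus have convergent spectral sequences starting from $H^{*}(\gr Y\otimes\F_{p})$ and $H^{*}(\End \gr Y)$, the second one multiplicative.

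In the cobar complex of $\gr\Gamma$ we have the cochains
\[
h_{i,j}=[t_{i}^{p^{j}}],\qquad b_{i,j}=\tfrac1p\, d[t_{i}^{p^{j+1}}],\qquad i\in J,\ j\geq0,
\]
of bidegrees $(1,p^{j}(p^{i}-1))$ and $(2,p^{j+1}(p^{i}-1))$. The cochain $b_{i,j}$ is an integral cocycle, and its class satisfies $p\,b_{i,j}=0$. By the calculation of the cohomology of the additive group \cite[I.4.27]{Jan}, $H^{*}(\gr\Gamma;\F_{p})$ is a free module over $\F_{p}[b_{i,j}]$ on the square-free monomials in the $h_{i,j}$. This includes the case $p=2$, where $b_{i,j}=h_{i,j}^{2}$. Note that the weights $|b_{i,j}|$ are pairwise distinct.

\subsection{Lines and cells}

\begin{defin}
Let $\sigma>0$. The \emph{excess} of a bidegree $(s,w)$ with respect to $\sigma$ is $s-w/\sigma$. A finite complex $X$ \emph{has the line} $(\sigma,c)$ if $H^{s,w}(X\otimes\F_{p})=0$ in all bidegrees of excess greater than $c$.
\end{defin}

\begin{lemma}\label{lem:lines}
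Suppose that $X$ has the line $(\sigma,c)$.
\begin{enumerate}
\item If $N$ is a comodule concentrated in weights $\geq w_{0}$, then $H^{s,w}(X\otimes N)=0$ whenever $s>(w-w_{0})/\sigma+c$.
\item If $Y$ is a finite complex with cells of excess at most $c'$, then $X\otimes Y$ has the line $(\sigma,c+c')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The second part is an induction on cells. For the first, by passing to filtered colimits we can assume that $N$ is finitely generated over $\Z_{(p)}$ in each weight. If $pN=0$, the $I$-adic filtration of $N$ can be refined to one with quotients $\F_{p}(w')$, where $w'\geq w_{0}$. Only finitely many of these affect a given weight, so the claim holds. In general, the cone of $p$ on $N$ is an extension of $N/p$ by $\Sigma N[p]$. It follows that $p$ acts surjectively on $H^{s,w}(X\otimes N)$ in the stated range, and this finitely generated $\Z_{(p)}$-module vanishes.
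\end{proof}

\begin{defin}
We call $b_{i,j}$ \emph{light} if $|b_{i,j}|\le p^{k}$ and \emph{heavy} otherwise. We write $e_{i}$ for the number of $j$ such that $b_{i,j}$ is light, and put
\[
\sigma_{1}=\tfrac35p^{k},\qquad\sigma_{2}=\tfrac34p^{k}.
\]
\end{defin}

We have $e_{i}\le k-i+1$ for $i\le k$, and $e_{i}=0$ for $i>k$. Moreover, there is a gap between the two kinds of generators:
\begin{equation}\label{eq:gap}
|b|\le\tfrac53\sigma_{1}\ \text{ if $b$ is light},\qquad |b|\geq2\sigma_{2}\ \text{ if $b$ is heavy}.
\end{equation}
To see the second inequality, write $|b_{i,j}|=p^{a}(1-p^{-i})$, where $a=i+j+1$. If this exceeds $p^{k}$, then $a\geq k+1$, and the case $p=2$, $i=1$, $a=k+1$ is excluded. In all other cases $|b_{i,j}|\geq\frac32p^{k}$.

If $b$ is a cohomology class of bidegree $(2,|b|)$ and $N\geq1$, we write
\[
F(b^{N}):=\fib\big(b^{N}\colon\one\to\Sigma^{2N}\one(-N|b|)\big).
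\]
This has a top cell $\one$ and one other cell, of bidegree $(1-2N,-N|b|)$. If $b$ is light, $N\geq3$ and $\sigma\geq\sigma_{1}$, the excess of the latter is at most $1-N/3\le0$.

\begin{lemma}\label{lem:count}
Let $Y$ be a filtered complex with
\[
\gr Y\simeq Y'\otimes\bigotimes_{b}F(b^{N_{b}}),
\]
where $b$ runs through the light $b_{i,j}$ with $i\in J$. Let $\sigma\in[\sigma_{1},\sigma_{2}]$ and assume that the cells of $Y'$ have excess at most $0$. Then $Y$ has the line $(\sigma,2\ell)$, where $\ell$ is the number of $i\in J$ with $i\le k$.
\end{lemma}

\begin{proof}
It is enough to treat $\gr Y$, and we can assume that $Y'=\one$. The light generators form a regular sequence. Thus, $H^{*}(\gr Y\otimes\F_{p})$ has a basis of products of
\begin{enumerate}
\item a square-free monomial in the $h_{i,j}$,
\item a monomial in the heavy generators, and
\item for each light $b$, a symbol of bidegree $(1-2r,-r|b|)$, where $1\le r\le N_{b}$.
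\end{enumerate}
We bound the excess of the factors belonging to one index $i$. Write $d=p^{i}-1$ and $e=e_{i}$. By \eqref{eq:gap}, heavy generators have non-positive excess, and so do the $h_{i,j}$ with $j>e$, since their weight is that of the heavy $b_{i,j-1}$.

For $j<e$, the symbol attached to $b_{i,j}$ has excess at most $-1+p^{j+1}d/\sigma$, and $h_{i,j}$ has the positive excess $1-p^{j}d/\sigma$. Together they contribute at most $(p^{j+1}-p^{j})d/\sigma$. Adding these up and including $h_{i,e}$, the total is at most
\[
(p^{e}-1)\,d/\sigma+\max(0,\,1-p^{e}d/\sigma).
\]
If $e\geq1$, then $p^{e}d=|b_{i,e-1}|\le\frac53\sigma$ and the total is less than $2$. If $e=0$ it is at most $1$. If $i>k$ it is $0$, since then $e=0$ and $d\geq\sigma$.
\end{proof}

\subsection{Koszul complexes}

The $b_{i,j}$ do not in general lift to the cohomology of $\Gamma$. We now show that the Koszul complex on suitable powers of the light ones does lift.

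\begin{prop}\label{prop:koszul}
For each $0\le m\le k$ there is a finite complex $Z_{m}$ over $\Gamma_{m}$ and a map $Z_{m}\to\one$, with cofibre $K_{m}$, such that for every $\sigma\in[\sigma_{1},\sigma_{2}]$:
\begin{enumerate}
\item the cells of $K_{m}$ have integral weight and excess at most $-1$;
\item $Z_{m}$ has the line $(\sigma,2m)$;
\item if $m\geq1$, the base change of $Z_{m}$ to $\Phi_{m}$ has the line $(\sigma,2)$;
\item the base change of $Z_{k}$ to $\Gamma_{\infty}$ has the line $(\sigma,2k)$.
\end{enumerate}
\end{prop}

\begin{proof}
List the light $b_{i,j}$ with $i\le m$ as $b_{1},\dots,b_{d}$, in order of increasing weight. We construct filtered complexes $Y_{0}=\one,Y_{1},\dots,Y_{d}$ with
\[
\gr Y_{l}\simeq F(b_{1}^{N_{1}})\otimes\dots\otimes F(b_{l}^{N_{l}}),\qquad N_{1},\dots,N_{l}\geq3 .
\]
Suppose that $Y=Y_{l-1}$ is given and write $b=b_{l}$. In the spectral sequence which starts from $E_{1}=H^{*}(\End\gr Y)$, the differential $d_{\rho}$ lowers filtration by $\rho$. We claim that some power of $b$ is a permanent cycle.

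The class $b$ is central in $E_{1}$, since it comes from the unit of a symmetric monoidal category, and $pb=0$. If a power $x$ of $b$ survives to $E_{\rho}$, then it is central there and
\[
d_{\rho}(x^{p})=p\,x^{p-1}d_{\rho}(x)=0 .
\]
Thus, $b^{p^{\rho}}$ survives to $E_{\rho+1}$. It remains to bound the length of a differential on $b^{N}$, independently of $N$.

The groups in $E_{1}$ are finitely generated, so they can only be non-zero in degrees where the cohomology of $\End(\gr Y)/p$ is. The object $\End(\gr Y)$ is built from finitely many shifts of $\gr Y$, and in the cohomology of $\gr Y/p$ the generators $b_{1},\dots,b_{l-1}$ are truncated. Hence every non-zero trigraded piece of $E_{1}$ lies in the degree of some $b^{r}\mu$. Here $\mu$ is one of finitely many fixed shifts, multiplied by a square-free monomial in the $h_{i,j}$ and by a monomial in the $v_{i}$ and in those $b_{i,j}$ which have larger weight than $b$.

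Call $w-s|b|/2$ the \emph{defect} of $(s,w)$. The class $b$ has defect zero. The polynomial generators occurring in $\mu$ have positive defect, and only finitely many generators of any kind have defect below a given bound. So there are finitely many $\mu$ of any given defect. The target of a differential on $b^{N}$ has bidegree $(2N+1,N|b|)$, whose defect is $-|b|/2$. For each of the finitely many possible $\mu$, the difference $N-r$ is determined by $\mu$, and therefore so is the drop in filtration from $b^{N}$ to $b^{r}\mu$. This proves the claim.

Choose $N_{l}\geq3$ such that $b^{N_{l}}$ is a permanent cycle, represent it by a filtered self-map of $Y$, and let $Y_{l}$ be the fibre. Finally, let $Z_{m}=Y_{d}$, with the projection onto its top cell.

The other cells of $Z_{m}$ have excess at most $0$, and the cells of $K_{m}$ are their suspensions. This gives (1). Parts (2), (3) and (4) follow from Lemma~\ref{lem:count}, as the associated graded commutes with base change. In (3), the factors $F(b^{N})$ coming from indices $i<m$ make up $Y'$. In (4), we use that every light generator has $i\le k$.
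\end{proof}

\subsection{The associated localizations}

\begin{construction}\label{con:CR}
For $0\le m\le k$ we define objects of $\D(\Gamma_{m})$ by
\[
Z_{m,r}=\fib(\one\to K_{m}^{\otimes r}),\qquad C_{m}=\varinjlim_{r}Z_{m,r},\qquad R_{m}=\varinjlim_{r}K_{m}^{\otimes r},
\]
so that $C_{m}\to\one\to R_{m}$ is a cofibre sequence. We write $Z$, $K$, $C$ and $R$ for the base changes of $Z_{k}$, $K_{k}$, $C_{k}$ and $R_{k}$ to $\BP_{*}\BP$.
\end{construction}

\begin{lemma}\label{lem:loc}
Let $\sigma\in[\sigma_{1},\sigma_{2}]$.
\begin{enumerate}
\item Each $Z_{m,r}$ has the lines stated for $Z_{m}$ in Proposition~\ref{prop:koszul}. In particular, if $N$ is a $\BP_{*}\BP$-comodule in weights $\geq0$, then $H^{s,w}(C\otimes N)=0$ for $s>w/\sigma_{2}+2k$.
\item Over any of $\Gamma_{m}$, $\Phi_{m}$ and, for $m=k$, $\Gamma_{\infty}$: if $X$ is a finite complex with a line $(\sigma,c)$ for some $c$, then $X\otimes R_{m}=0$.
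\item The map $\one\to R$ is the finite localization away from $Z$. In particular, $[C,\Sigma^{s}R]=0$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $Z_{m,r}$ is an iterated extension of the $Z_{m}\otimes K_{m}^{\otimes r'}$ with $0\le r'<r$, so (1) follows from Lemma~\ref{lem:lines}. By the same lemma, $X\otimes K_{m}^{\otimes r}$ has the line $(\sigma,c-r)$. So all cohomology groups of $X\otimes R_{m}$ vanish, which is (2).

In particular, $Z\otimes R=0$. The dual $Z^{\vee}$ is a retract of $Z^{\vee}\otimes Z\otimes Z^{\vee}$, so $Z^{\vee}\otimes R=0$ as well, and there are no non-zero maps from shifts of $Z$ to $R$. As $C$ is a colimit of extensions of shifts of $Z$, this gives (3).
\end{proof}

\section{The characteristic of the localization}\label{sec:char}

In this section we show that the unit of $R$ is annihilated by $p^{O(k^{2})}$. We also record a much better bound for the cohomology of $C$ in non-zero weights.

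\subsection{A single generator}

Over $\Phi_{m}$ the element $t_{m}$ is primitive, so the $b_{m,j}$ are actual cohomology classes of order $p$, and $R_{m}$ can be made explicit.

\begin{prop}\label{prop:fibre}
Let $1\le m\le k$. The groups $H^{s,*}(\Phi_{m};R_{m})$ are annihilated by $p^{e_{m}}$ for all $s$, and by $p$ for $s\le-2$.
\end{prop}

\begin{proof}
We work over $\Phi_{m}$ and abbreviate $e=e_{m}$, $b_{j}=b_{m,j}$ and $h_{j}=h_{m,j}$. Let
\[
L=\bigotimes_{j<e}\fib(\one\to b_{j}^{-1}\one)=\varinjlim_{N}\bigotimes_{j<e}F(b_{j}^{N}),\qquad L'=\cofib(L\to\one).
\]
The finite stages of $L$ have lines by Lemma~\ref{lem:count}, so that $L\otimes R_{m}=0$ by Lemma~\ref{lem:loc}.

The object $L'$ has a filtration of length $e$ whose quotients are sums of shifts of localizations $(\prod_{j\in S}b_{j})^{-1}\one$, with $S$ non-empty. A light class has positive excess and $Z_{m}$ has a line, so $Z_{m}\otimes b_{j}^{-1}\one=0$ for $j<e$. Hence $C_{m}\otimes L'=0$, and
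\[
R_{m}\simeq R_{m}\otimes L'\simeq L'.
\]
Since $pb_{j}=0$, the cohomology of each filtration quotient of $L'$ is annihilated by $p$. This proves the first claim.

For $s\le-2$ we have $H^{s}(L')\simeq H^{s+1}(L)$, a group of bounded exponent. If it were not annihilated by $p$, it would have a cyclic summand of order at least $p^{2}$, whose generator would give a non-zero class in the homology of the Bockstein $\beta$ acting on $H^{*}(L/p)$. It is thus enough to show that this homology vanishes in negative degrees.

The $b_{j}$ form a regular sequence in $H^{*}(\one/p)$, so that additively
\[
H^{*}(L/p)\simeq\F_{p}[v_{1},\dots,v_{m}]\otimes\Lambda(h_{0},h_{1},\dots)\otimes\F_{p}[b_{j}\mid j\geq e]\otimes\bigotimes_{j<e}\Sigma^{-1}\big(\F_{p}[b_{j}^{\pm1}]/\F_{p}[b_{j}]\big).
\]
The natural map $\Sigma^{-e}(b_{0}\cdots b_{e-1})^{-1}\one\to L$ is surjective on cohomology modulo $p$. Therefore $\beta$ is induced, up to sign, by the derivation of $H^{*}(\one/p)$ which is linear over the $b_{j}$ and over $v_{1},\dots,v_{m-1}$, and satisfies
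\[
\beta(v_{m})=\pm h_{0},\qquad\beta(h_{0})=0,\qquad\beta(h_{j+1})=b_{j}.
\]
Filter by the degree in $v_{m}$. The associated graded complex is the tensor product of $\F_{p}[v_{1},\dots,v_{m}]\otimes\Lambda(h_{0})$, with zero differential, and of one two-term complex for each pair $(h_{j+1},b_{j})$. The homology of the latter is spanned by $1$ if $j\geq e$, and by the desuspension of $h_{j+1}b_{j}^{-1}$ if $j<e$. Both have degree zero. The Bockstein homology is thus concentrated in degrees $0$ and $1$, as needed.
\end{proof}

\subsection{Induction on the generators}

We now combine the calculation above with the vanishing line for $Z_{m-1}$. The gap between $\sigma_{1}$ and $\sigma_{2}$ is what limits the number of obstructions.

\begin{prop}\label{prop:step}
Let $1\le m\le k$ and suppose that $p^{a}$ annihilates the unit in $H^{0,0}(\Gamma_{m-1};R_{m-1})$. Then $p^{a+2e_{m}+10m-7}$ annihilates the unit in $H^{0,0}(\Gamma_{m};R_{m})$.
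\end{prop}

\begin{proof}
By assumption, $p^{a}\colon\one\to\one$ lifts to $C_{m-1}$, and hence to a finite stage $Z'=Z_{m-1,r_{0}}$. Let $z\colon\one\to Z'$ be a lift. By Lemma~\ref{lem:loc}, $Z'$ has the line $(\sigma_{2},2m-2)$.

Base change from $\Gamma_{m-1}$-comodules to $\Gamma_{m}$-comodules is exact. Let $\pi_{*}$ be its derived right adjoint, on complexes with cohomology bounded below, and put
\[
F_{r}=\pi_{*}(K_{m}^{\otimes r}).
\]
We first identify the underlying modules of the cohomology comodules $\Hs^{j}(F_{r})$. These are the groups $H^{j,*}(\Gamma_{m-1};\Gamma_{m-1}\otimes F_{r})$. The comodule $\Gamma_{m-1}$ is a filtered colimit of finite free ones, so the projection formula applies to it. Its base change is $A_{m}[t_{1},\dots,t_{m-1}]$, the comodule coinduced from $\Phi_{m}$. By change of rings \cite[A1.3.12, 7.1.3]{Rav}, we obtain
\begin{equation}\label{eq:sheaves}
\Hs^{j}(F_{r})\simeq H^{j,*}(\Phi_{m};K_{m}^{\otimes r}).
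\end{equation}

For $j\geq0$, consider the groups
\[
G_{j}=\varinjlim_{r}H^{0,0}\big(\Gamma_{m-1};Z'\otimes\tau^{\le-j}F_{r}\big).
\]
The adjoint of $\one\to K_{m}^{\otimes r}$ factors uniquely through $\tau^{\le0}F_{r}$. Tensoring with $z$ gives an element of $G_{0}$. Its image under the map
\[
G_{0}\to\varinjlim_{r}H^{0,0}(\Gamma_{m-1};F_{r})\simeq H^{0,0}(\Gamma_{m};R_{m})
\]
induced by $Z'\to\one$ is $p^{a}$ times the unit. It is therefore enough to show that $G_{0}$ is annihilated by $p^{2e_{m}+10m-7}$.

We have exact sequences
\[
G_{j+1}\to G_{j}\to H^{j,0}\big(\Gamma_{m-1};Z'\otimes\varinjlim_{r}\Hs^{-j}(F_{r})\big).
\]
By \eqref{eq:sheaves} and Proposition~\ref{prop:fibre}, the right-hand group is annihilated by $p^{e_{m}}$ for $j=0,1$, and by $p$ for $j\geq2$. So the result will follow once we know that $G_{10m-5}=0$.

If $i\geq2$, then $\Hs^{-i}(F_{r})\simeq H^{1-i,*}(\Phi_{m};Z_{m,r})$. Over $\Phi_{m}$ the complex $Z_{m,r}$ has the line $(\sigma_{1},2)$, so this comodule is concentrated in weights at least $-(i+1)\sigma_{1}$. By Lemma~\ref{lem:lines}, the group $H^{i,0}(Z'\otimes\Hs^{-i}(F_{r}))$ vanishes as soon as
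\[
i>(i+1)\frac{\sigma_{1}}{\sigma_{2}}+2m-2=\frac45(i+1)+2m-2,
\]
that is, for $i\geq10m-5$. Each $\tau^{\le-(10m-5)}F_{r}$ is a finite extension of the corresponding $\Sigma^{i}\Hs^{-i}(F_{r})$. Thus, every term of the colimit defining $G_{10m-5}$ vanishes.
\end{proof}

\begin{thm}\label{thm:algebraic}
The unit of $R$ is annihilated by $p^{6k^{2}-k}$. Equivalently, multiplication by $p^{6k^{2}-k}$ on $\one$ factors through $C$.
\end{thm}

\begin{proof}
We have $Z_{0}=\one$ and $R_{0}=0$. By Proposition~\ref{prop:step}, the unit of $R_{k}$ is annihilated by $p^{a}$, where
\[
a=\sum_{m=1}^{k}(2e_{m}+10m-7)\le k(k+1)+5k(k+1)-7k=6k^{2}-k .
\]
The same then holds after base change to $\BP_{*}\BP$.
\end{proof}

\subsection{Adams operations}

The following is due to Burklund in the case of the unit \cite{Bur}.

\begin{lemma}\label{lem:adams}
If $w$ is a non-zero integer, then $H^{s,w}(\Gamma_{\infty};\one)$ and $H^{s,w}(C)$ are annihilated by $p^{2+\operatorname{val}(w)}$. If $w$ is not an integer, these groups vanish.
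\end{lemma}

\begin{proof}
The second claim holds because $C$ is built from cells of integral weight. For the first, identify comodules concentrated in integral weights with quasi-coherent sheaves on the moduli stack of formal groups over $\Z_{(p)}$. Let $\lambda=1+p$ if $p$ is odd and $\lambda=5$ if $p=2$.

Multiplication by $\lambda$ is a natural automorphism of formal groups. It induces a natural automorphism $\psi$ of the identity functor on such sheaves, and hence on their derived $\infty$-category and on the localizing subcategory of $\D(\Gamma_{\infty})$ generated by cells of integral weight. Replacing $\psi$ by its inverse if necessary, it acts on $\one(w)$ by $\lambda^{w}$.

By Lemma~\ref{lem:loc}, the map $[C,C]\to[C,\one]$ is a bijection. Since $\psi$ is the identity on $\one$, naturality implies that it is the identity on $C$ as well. If $f$ is a map from $\one(w)$ to a suspension of $\one$ or of $C$, we deduce that $f=\lambda^{w}f$. As $\operatorname{val}(\lambda^{w}-1)\le2+\operatorname{val}(w)$, the result follows.
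\end{proof}

\section{Passage to synthetic spectra}\label{sec:syn}

In this section we extend $C$ from the special fibre to the whole deformation, and show that the factorization of Theorem~\ref{thm:algebraic} extends with it at a small cost.

\subsection{Recollections}

Let $\Syn$ be the $p$-localization of the $\infty$-category of synthetic spectra based on $\MU$, with unit $\Sph=\nu S_{(p)}$. To match the algebraic indexing, we put
\[
\pi^{s,w}X=[\Sigma^{-s}\nu S^{2w},X],
\]
which is $\pi_{2w-s,2w}X$ in the notation of \cite{Pst}. Multiplication by $\tau$ is a map $\pi^{s+1,w+1/2}\to\pi^{s,w}$ and preserves the stem. We use the following facts.

\begin{enumerate}
\item The bigraded spheres are compact and invertible, and they generate $\Syn$ under colimits \cite[\S4.1, \S6.1]{Pst}.
\item The cofibre $C\tau$ is a commutative algebra. There is a symmetric monoidal equivalence between $C\tau$-modules and $\D(\Gamma_{\infty})$, under which $\pi^{s,w}$ corresponds to $H^{s,w}$ and $\nu X/\tau$ to the comodule $\BP_{*}X$ \cite[\S4.5]{Pst}. Here we identify $p$-local $\MU_{*}\MU$-comodules with $\BP_{*}\BP$-comodules \cite{HoSt}.
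\item The map $\pi^{s,w}\nu X\to\pi_{2w-s}X$ is an isomorphism for $s\le0$ \cite[\S4.6]{Pst}.
\item Let $X$ be connective. Then $\nu X$ is $\tau$-complete, and the image of $\pi^{s,w}\nu X$ in $\pi_{2w-s}X$ consists of the classes of Adams--Novikov filtration at least $s$. A class on the $E_{2}$-page survives to $E_{r+1}$ if and only if it lifts to $\nu X/\tau^{r}$, and is a permanent cycle if and only if it lifts to $\nu X$ \cite[\S9, Appendix A]{BHS}.
\end{enumerate}

If $X$ is connective, the normalized cobar complex shows that $H^{s,w}(\BP_{*}X)=0$ for $s>w$. By completeness, $\pi^{s,w}\nu X=0$ for $s>w+1$. In particular, a class in $\pi^{s,w}\nu X$ which is divisible by every power of $\tau$ is zero.

\subsection{Extending the localization}

We regard objects of $\D(\Gamma_{\infty})$ as synthetic spectra by forgetting the $C\tau$-module structure. In this section $\otimes$ denotes the tensor product of $\Syn$, and we write $K^{r}$ for the $r$-th tensor power of $K$ over $C\tau$.

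\begin{prop}\label{prop:lift}
There is a map of synthetic spectra $\widetilde{C}\to\Sph$ whose reduction modulo $\tau$ is equivalent, as a map of $C\tau$-modules, to $C\to C\tau$.
\end{prop}

\begin{proof}
The synthetic spectrum $Z$ is a finite extension of shifts of $C\tau$, so it is compact and dualizable. Finite localization \cite{Mil}, \cite[3.3.3]{HPS} provides a cofibre sequence
\[
\widetilde{C}\to\Sph\to\widetilde{R},
\]
in which $\widetilde{C}$ belongs to the localizing subcategory generated by the bigraded shifts of $Z$, and $\widetilde{R}\otimes Z=0$. By its construction $C$ belongs to the same subcategory, so that $\widetilde{R}\otimes C=0$.

We claim that $Z\otimes R=0$. The object $Z\otimes C\tau$ is an extension of two shifts of $Z$. So there is a constant $c$ such that its homotopy groups vanish in all bidegrees of excess greater than $c$, with respect to $\sigma_{2}$. The object $Z\otimes K^{r}$ is built from shifts of $Z\otimes C\tau$ by the bidegrees of the cells of $K^{r}$, which have excess at most $-r$. Its homotopy groups thus vanish in excess greater than $c-r$. Passing to the colimit proves the claim.

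It follows that $\widetilde{C}\otimes R=0$. Therefore, both maps in
\[
\widetilde{C}\otimes C\tau\longleftarrow\widetilde{C}\otimes C\longrightarrow\Sph\otimes C
\]
are equivalences. They are maps of $C\tau$-modules over $C\tau$, for the module structures coming from the second factor.
\end{proof}

\begin{prop}\label{prop:factor}
For every $r\geq1$ there is a class $z_{r}\in\pi^{0,0}(\widetilde{C}/\tau^{r})$ whose image in $\pi^{0,0}(\Sph/\tau^{r})$ is $p^{6k^{2}+5k}$.
\end{prop}

\begin{proof}
Theorem~\ref{thm:algebraic} provides a class $z\in\pi^{0,0}(\widetilde{C}/\tau)=H^{0,0}(C)$ whose image is $p^{6k^{2}-k}$. The obstruction to lifting a class from $\widetilde{C}/\tau^{j}$ to $\widetilde{C}/\tau^{j+1}$ lies in $H^{j+1,j/2}(C)$.

This group vanishes if $j$ is odd. If $j=2u$, its bidegree has excess at least $u+1$, as $\sigma_{2}\geq1$, and so by Lemma~\ref{lem:loc} it vanishes for $u\geq2k$. For the remaining values of $u$, it is annihilated by $p^{2+\operatorname{val}(u)}$ by Lemma~\ref{lem:adams}. Since
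\[
\sum_{u=1}^{2k-1}(2+\operatorname{val}(u))\le6k,
\]
the class $p^{6k}z$ lifts to $\widetilde{C}/\tau^{r}$ for every $r$.

Finally, $H^{j,j/2}(\one)=0$ for $j>0$, so that $\pi^{0,0}(\Sph/\tau^{r})$ injects into $\pi^{0,0}(\Sph/\tau)$. The image of any such lift is thus $p^{6k^{2}+5k}$.
\end{proof}

\subsection{Classes of high filtration}

We can now prove Theorem~\ref{thm:B} in its synthetic form.

\begin{thm}\label{thm:general}
Let $X$ be a connective $p$-local spectrum. If $s\geq3k+2$ and the stem $n=2w-s$ is at most $p^{k}$, then $\pi^{s,w}\nu X$ is annihilated by $p^{6k^{2}+5k}$. In particular, so is every class in $\pi_{n}X$ of Adams--Novikov filtration at least $3k+2$.
\end{thm}

\begin{proof}
We first check that the relevant bidegrees lie above the line. Let $s'\geq3k+2$ and $w'=(n+s')/2$. As $2\sigma_{2}=\frac32p^{k}\geq3$, we have
\[
s'-\frac{w'}{\sigma_{2}}=s'-\frac{n+s'}{2\sigma_{2}}\geq\frac23s'-\frac23>2k .
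\]
By Lemma~\ref{lem:loc}, $H^{s',w'}(C\otimes_{C\tau}\BP_{*}X)=0$.

By Proposition~\ref{prop:lift}, the reduction of $\widetilde{C}\otimes\nu X$ modulo $\tau$ is $C\otimes_{C\tau}\BP_{*}X$. Filtering by powers of $\tau$, we deduce that
\[
\pi^{s,w}\big((\widetilde{C}/\tau^{r})\otimes\nu X\big)=0\qquad\text{for all }r\geq1 .
\]
If $x\in\pi^{s,w}\nu X$, then $z_{r}\otimes x$ lies in this group. Its image in $\pi^{s,w}(\nu X/\tau^{r})$ is the reduction of $p^{6k^{2}+5k}x$, by Proposition~\ref{prop:factor}. Hence $p^{6k^{2}+5k}x$ is divisible by every power of $\tau$, and so it is zero. The last sentence follows from (4) above.
\end{proof}

\begin{rem}
Some lower bound on the filtration is necessary, as the Moore spectra $S/p^{N}$ show. The proof gives no information about the first $3k+1$ lines, and it is only there that we use anything specific to the sphere.
\end{rem}

\section{The stable stems}\label{sec:app}

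In this section we bound the contribution of the first few lines in the case of the sphere, and deduce the remaining statements of the introduction.

\begin{thm}\label{thm:sphere}
If $0<n\le p^{k}$, then $p^{6k(k+2)}$ annihilates $\pi^{s,w}\Sph$ for all $(s,w)$ of stem $n$. In particular, it annihilates $\pi_{n}S_{(p)}$.
\end{thm}

\begin{proof}
For $s\geq3k+2$ this follows from Theorem~\ref{thm:general}. Otherwise, filter $\pi^{s,w}\Sph$ by the images of the powers of $\tau$. The image of the group in filtration $3k+2$ is annihilated by $p^{6k^{2}+5k}$. The quotient by this image is an iterated extension of subquotients of the groups
\[
H^{s',(n+s')/2}(\one),\qquad1\le s'\le3k+1,
\]
as those with $s'\le0$ vanish in positive stems.

The integral weights $u=(n+s')/2$ which occur are at most $2k$ consecutive positive integers, all less than $p^{k+1}$. Their valuations add up to at most $2k+k$. By Lemma~\ref{lem:adams}, the quotient is annihilated by $p^{4k+3k}$. We conclude by observing that $6k^{2}+5k+7k=6k(k+2)$. Taking $s=0$ gives the statement about $\pi_{n}S_{(p)}$.
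\end{proof}

\begin{cor}\label{cor:motivic}
If $0<n\le p^{k}$, then for every $w\in\Z$ the group $\pi_{n,w}$ of the $p$-complete motivic sphere over $\mathbb{C}$ is annihilated by $p^{6k(k+2)}$.
\end{cor}

\begin{proof}
By \cite[\S7.5]{Pst}, $p$-complete cellular motivic spectra over $\mathbb{C}$ are equivalent to $p$-complete even synthetic spectra based on $\MU$. This identifies the given group with $\pi^{2w-n,w}$ of the $p$-completion of $\Sph$. The homotopy groups of $\Sph$ are finitely generated over $\Z_{(p)}$, so this is the $p$-completion of $\pi^{2w-n,w}\Sph$, and Theorem~\ref{thm:sphere} applies.
\end{proof}

\begin{cor}\label{cor:cycles}
Let $X$ be a connective $p$-local spectrum and let $y\in H^{s,w}(\BP_{*}X)$ be a class in stem $n\le p^{k}$ which survives to $E_{3k+2}$. Then $p^{6k^{2}+5k}y$ is a permanent cycle.
\end{cor}

\begin{proof}
The class $y$ lifts to $\nu X/\tau^{3k+1}$. The obstruction to lifting further to $\nu X$ is a homotopy class of $\nu X$ in stem $n-1$ and filtration $s+3k+2$. As $s\geq0$, it is annihilated by $p^{6k^{2}+5k}$ by Theorem~\ref{thm:general}.
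\end{proof}

\begin{cor}\label{cor:exotic}
There is a constant $c$ such that for all $n\geq5$ the exponent of $\operatorname{coker}J_{n}$, and hence that of $\Theta_{n}/bP_{n+1}$, is at most $e^{c\sqrt{n}}$.
\end{cor}

\begin{proof}
By Kervaire and Milnor \cite{KM}, the group of homotopy spheres modulo those bounding parallelizable manifolds embeds into $\operatorname{coker}J_{n}$. The $p$-primary part of the latter vanishes for $n<2p^{2}-2p-2$ \cite[Chapter 4]{Rav}, so that only primes $p\le\sqrt{n}+1$ contribute. Apply Theorem~\ref{thm:sphere} to each of them, with $k=\lceil\log_{p}n\rceil$. The logarithm of the exponent is then at most a constant multiple of
\[
\sum_{p\le\sqrt{n}+1}\frac{\log^{2}n}{\log p},
\]
which is $O(\sqrt{n})$ by Chebyshev's bound on the number of primes.
\end{proof}

\end{document}
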